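\documentclass[11pt]{amsart}
\usepackage[top=30mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb}
\usepackage{cleveref}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bdy}{\partial}
\newcommand{\from}{\colon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Mutual singularity of stationary measures]{Stationary measures on the circle from Fuchsian lattices are mutually singular or agree after finite averaging}
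\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stationary measure of a finitely supported random walk on a lattice in $\PSL(2,\RR)$ is now known to be singular with respect to the Lebesgue measure.
We determine when two such measures are singular with respect to each other.
For two walks on the same lattice, or on any two uniform lattices, we prove that the measures are mutually singular unless the walks can be started from finitely supported distributions so as to have exactly the same limit distribution.
This happens if and only if the lattices are commensurable and the two Green functions, after finite averaging on both sides, are proportional outside a finite set.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A probability distribution $\mu$ on a lattice $\Gamma$ in $\PSL(2,\RR)$ is said to be \emph{admissible} if its support is finite and generates $\Gamma$ as a semigroup.
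The $\mu$-random walk converges almost surely to a point of $S^1 = \bdy_\infty \HH^2$, and the law $\nu$ of this point is the \emph{stationary measure}.
If the walk starts from a distribution $\alpha$ instead of the identity, the limit has law $\alpha * \nu = \sum_x \alpha(x)\, x\nu$.
The \emph{Green function} of the walk is $G = \sum_{n \geqslant 0} \mu^{*n}$.

\medskip
A basic problem is to locate the measure class of $\nu$.
Guivarc'h--Kaimanovich--Ledrappier conjectured that it is never the Lebesgue class; see \cite{Der-Kle-Nav}, \cite{Kai-LeP}.
For non-uniform lattices this goes back to Guivarc'h--Le Jan \cite{Gui-LeJ}, and Azemar--Gadre \cite{Aze-Gad} showed that the singularity survives every quasi-symmetry of the circle.
For uniform lattices the conjecture was recently proved by B\'enard \cite{Ben} and by Kosenko--Tiozzo \cite{Kos-Tio}, and Bogachev \cite{Bog} extended it to cocompact Kleinian groups.

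\medskip
These results separate stationary measures from measures of geometric origin.
They leave open how stationary measures are placed relative to one another, that is, what the class of $\nu$ remembers about $\Gamma$ and $\mu$.
Our main result answers this question.

\begin{theorem}
\label{t:main}
Suppose that $\Gamma$ and $\Gamma'$ are lattices in $\PSL(2,\RR)$ that are both uniform, or are commensurable (for instance, equal).
Suppose that $\mu$ and $\mu'$ are admissible distributions on them, with stationary measures $\nu, \nu'$ and Green functions $G, G'$.
Then the following are equivalent.
\begin{enumerate}
\item The measures $\nu$ and $\nu'$ are not mutually singular.
\item There are finitely supported probability distributions $\alpha$ on $\Gamma$ and $\alpha'$ on $\Gamma'$ such that
\[
\alpha * \nu = \alpha' * \nu'.
\]
\item The lattices are commensurable, and there are finitely supported probability distributions $\alpha, \beta$ on $\Gamma$ and $\alpha', \beta'$ on $\Gamma'$ and a constant $c > 0$ such that
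\[
\alpha * G * \beta = c\, \alpha' * G' * \beta'
\]
at all but finitely many elements of $\Gamma \cap \Gamma'$.
\end{enumerate}
\end{theorem}

Thus a measurable coincidence at infinity is always caused by an exact identity with finitely many terms.
No symmetry is assumed and the lattices may have torsion.
Finite support cannot be dropped, since every lattice carries an infinitely supported walk with the Lebesgue measure as its stationary measure \cite{Fur}.

\subsection{Walks with the same measure class:}
The familiar coincidences illustrate condition (3).
If $\mu' = \mu * \mu$ then $G = (1+\mu) * G'$.
If $\mu = \mu_1 * \mu_2$ and $\mu' = \mu_2 * \mu_1$ then $G' = 1 + \mu_2 * G * \mu_1$.
Less obvious coincidences occur in the explicit family of walks on the modular group analysed by Forghani--Kaimanovich \cite{For-Kai}.
They also show that distributions with equivalent stationary measures can have a convolution or a convex combination whose stationary measure is singular to both.
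See \cite{Kai2} for nearest neighbour walks on free groups.

\medskip
The general criteria known to us are asymptotic.
Following Blach\`ere--Ha\"issinsky--Mathieu \cite{Bla-Hai-Mat}, they equate non-singularity with the comparability of two metrics up to a bounded error, which here means that $G/G'$ is bounded above and below.
\Cref{t:main} upgrades this comparison to an equality.

\subsection{Algebraic consequences:}
The Green function is the inverse of $1 - \mu$, so condition (3) is a rational identity in the group algebra.
It can be turned into a polynomial one.

\begin{corollary}
\label{c:matrix}
Suppose that $\Gamma = \Gamma'$ is torsion-free.
Then $\nu$ and $\nu'$ are not mutually singular if and only if there are finitely supported probability distributions $\alpha, \beta, \alpha', \beta'$, a constant $c>0$, an element $d \in \RR\Gamma$ and an integer $s \geqslant 0$ such that
\[
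\begin{pmatrix} 1-\mu & 0 & \beta \\ 0 & 1-\mu' & \beta' \\ \alpha & -c\alpha' & d \end{pmatrix} \oplus I_s
\]
is the product of a $(3+s) \times (2+s)$ matrix and a $(2+s) \times (3+s)$ matrix over $\RR\Gamma$.
In particular, the non-singular pairs $(\mu, \mu')$ with given supports form a countable union of semi-algebraic sets defined over $\QQ$.
\end{corollary}

Passing to an abelian quotient gives a test for singularity that is easy to apply.

\begin{corollary}
\label{c:abelian}
Suppose that $\Gamma = \Gamma'$ and that $\psi \from \Gamma \to \ZZ^n$ is a surjective homomorphism with $n \geqslant 3$.
If $\nu$ and $\nu'$ are not mutually singular then the Laurent polynomials $P = 1 - \sum \mu(\gamma) z^{\psi(\gamma)}$ and $P' = 1 - \sum \mu'(\gamma) z^{\psi(\gamma)}$ have the same irreducible factors vanishing at $(1, \dots, 1)$.
In particular, on a closed surface group, distinct distributions whose support is the set of standard generators and their inverses have mutually singular stationary measures.
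\end{corollary}

\subsection{Quasi-symmetries:}
The theorem of \cite{Aze-Gad} says that the stationary measure of an admissible walk on a non-uniform lattice is singular to every doubling measure.
For a uniform lattice $\nu$ is itself doubling (see \Cref{s:commensurability}).
So their theorem separates uniform from non-uniform lattices, while any two stationary measures from uniform lattices differ by some quasi-symmetry.
If a quasi-symmetry conjugates $\Gamma$ to a lattice then it pushes $\nu$ to a stationary measure for that lattice, and \Cref{t:main} applies to the image.

\medskip
The only pairs of lattices left uncovered are the incommensurable non-uniform ones.
We also do not bound the supports of the distributions in \Cref{t:main}, and our argument is specific to dimension two.

\subsection{Outline of the proof:}
Two ideas come from Kosenko--Tiozzo \cite{Kos-Tio}.
The first is to compare geodesic currents using ergodicity.
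The second is that the translates of finitely many functions along the axis of a hyperbolic element span a small subspace of $L^2$.
They use one axis to show that this subspace is proper.
We use two axes and show that the two subspaces meet in a finite dimensional space.

\medskip
When the two currents are proportional, the two walks have the same flux across every geodesic.
This is a linear relation between translates of $\nu$ and $\nu'$, but it has infinitely many terms.
The heart of the paper is \Cref{p:key}, which cuts such a relation down to finite ones.
The difference of the fluxes is a closed form, and its primitive can be computed along either of two rays.
This confines the primitive to a finite dimensional space, and a decay estimate then forces it to be a finite sum.
We apply the proposition once on the boundary to get (2), and once in the group to get (3).

\medskip
Commensurability is proved separately in \Cref{s:commensurability}, by magnifying the measures in the spirit of Hochman \cite{Hoc} and applying Ratner's theory.
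That section uses the theorem of B\'enard and Kosenko--Tiozzo.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Green functions and currents}
\label{s:currents}

We write $(a*b)(y) = \sum_x a(x) b(x^{-1}y)$ and $G(x,y) = G(x^{-1}y)$.
We identify $\RR\Gamma$ with the finitely supported functions on $\Gamma$, so that $1 = \delta_e$.
Objects attached to $\mu'$ carry a prime, and objects attached to the reflected distribution $\check\mu(x) = \mu(x^{-1})$ carry a check.
The symbols $\lesssim$ and $\asymp$ denote comparison up to multiplicative constants.

\medskip
The group $\Gamma$ is word hyperbolic; let $\ol\Gamma = \Gamma \cup \bdy\Gamma$.
If $\Gamma$ is uniform then $\bdy\Gamma = S^1$.
Otherwise the orbit map extends to a continuous surjection $\bdy\Gamma \to S^1$ that is injective off a countable set \cite{Flo}.
The walk converges to $\bdy\Gamma$ and its limit law is non-atomic with full support.
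So we lose nothing by regarding $\nu$ as a measure on $\bdy\Gamma$.
Commensurable lattices have the same boundary and the same map to $S^1$.

\medskip
We use the following known facts.

\begin{itemize}
\item[(G1)] Convolution by $\mu$ has spectral radius less than one on $\ell^2(\Gamma)$ \cite{Day}.
Hence right convolution by $1-\mu$ is invertible on $\ell^2(\Gamma)$, with inverse given by $G \in \ell^2(\Gamma)$.
Moreover $\mu^{*j}(y) \lesssim \theta^j$ for some $\theta<1$, and $G(y)$ decays exponentially in the word length $|y|$.
Admissibility gives the Harnack inequalities $G(sy) \asymp G(y) \asymp G(ys)$ and $u(ys) \asymp u(y)$, for fixed $s$ and positive harmonic $u$.

\item[(G2)] The \emph{Na\"im kernel}
\[
\Theta(x,y) = \frac{G(x,y)}{G(x,e)\,G(e,y)}
\]
extends to a positive continuous function on $\ol\Gamma \times \ol\Gamma$ minus the diagonal of $\bdy\Gamma$.
This is a consequence of the strong Ancona inequalities; see \cite{Anc}, \cite{Izu-Nes-Oka}, \cite{Gou}.

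\item[(G3)] The Martin kernel $K(x,\xi) = \lim_{y \to \xi} G(x,y)/G(y) = G(x,e)\Theta(x,\xi)$ is the density of $x\nu$ with respect to $\nu$.
Every non-negative harmonic function is $\int K(\cdot,\xi)\, df(\xi)$ for a unique finite positive measure $f$ on $\bdy\Gamma$, and the constant $1$ corresponds to $\nu$.
See \cite{Anc}, \cite[Sections 24 and 27]{Woe}.

\item[(G4)] Every finite index subgroup of $\Gamma$ acts ergodically on $(\bdy\Gamma \times \bdy\Gamma, \check\nu \times \nu)$.
This is double ergodicity \cite{Kai1}, applied to the walk of first returns to the subgroup.
\end{itemize}

For $\eta \in \bdy\Gamma$ we denote the Martin kernel of the reflected walk by
\[
v_\eta(y) = \frac{d(y\check\nu)}{d\check\nu}(\eta) = G(y)\,\Theta(\eta,y).
\]
It satisfies $v_\eta * (1-\mu) = 0$, and $v_\eta \lesssim G$ on every closed subset of $\ol\Gamma - \{\eta\}$.
The definitions give
\begin{equation}
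\label{e:cocycle}
\Theta(\gamma^{-1}\eta, \gamma^{-1}\xi)\, v_\eta(\gamma)\, K(\gamma,\xi) = \Theta(\eta,\xi).
\end{equation}
So the \emph{current} $J = \Theta \cdot (\check\nu \times \nu)$ is a $\Gamma$-invariant Radon measure on pairs of distinct boundary points.

\begin{lemma}
\label{l:sup}
We have $\sup_\xi K(y,\xi) \asymp 1/G(y)$.
\end{lemma}

\begin{proof}
Counting only the paths that visit $y$ gives $G(e)\,G(z) \geqslant G(y)\,G(y,z)$, and hence the upper bound.
For the lower bound, write $1/K(y,\xi) = K(y^{-1},y^{-1}\xi) = G(y)\,\Theta(y^{-1},y^{-1}\xi)$.
Choose $\xi$ so that $y^{-1}\xi$ is a definite distance from $y^{-1}$ in $\ol\Gamma$, and apply (G2).
\end{proof}

Now suppose that $\Gamma$ and $\Gamma'$ are commensurable, and set $\Gamma_0 = \Gamma \cap \Gamma'$.
We fix a convex cocompact action of $\Gamma_0$ on $\HH^2$.
In the uniform case it is the given action; otherwise we open the cusps into funnels.
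The common boundary is then the limit set $\Lambda \subseteq S^1$ of this action.
We fix a point $o$ with trivial stabiliser and identify $y \in \Gamma_0$ with $yo$.

\begin{lemma}
\label{l:currents}
Suppose that $\nu$ and $\nu'$ are not mutually singular.
Then the densities $d\nu'/d\nu$ and $\phi = d\check\nu'/d\check\nu$ exist and are positive and continuous, and $G \asymp G'$ on $\Gamma_0$.
Moreover, there is $\kappa>0$ such that for all $\eta \in \Lambda$
\begin{equation}
\label{e:slices}
\Theta(\eta,\cdot)\,\nu = \kappa\, \phi(\eta)\, \Theta'(\eta,\cdot)\, \nu'.
\end{equation}
\end{lemma}

\begin{proof}
We use the Hopf argument.
The current $J$ defines a compactly supported probability measure $m$ on $\Gamma_0 \backslash T^1\HH^2$ that is invariant under the geodesic flow, and $m$ is ergodic by (G4).
Geodesics with the same forward endpoint are asymptotic.
So by the ergodic theorem, for $\nu$-almost every $\xi$ all rays to $\xi$ equidistribute with respect to $m$.
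The same holds for $\nu'$ and $m'$.
Some $\xi$ is typical for both measures, so $m = m'$ and $J = \kappa J'$.

\medskip
It follows that $\nu, \nu'$ are equivalent, that $\check\nu, \check\nu'$ are equivalent, and that almost everywhere
\[
\kappa\, \phi(\eta)\, \frac{d\nu'}{d\nu}(\xi) = \frac{\Theta(\eta,\xi)}{\Theta'(\eta,\xi)}.
\]
Fixing two typical values of one variable, we see that the density in the other variable has a positive continuous version.
The identity then holds for all $\eta \neq \xi$, which is \eqref{e:slices}.
Finally $K(y,\cdot) \asymp K'(y,\cdot)$ uniformly in $y \in \Gamma_0$, so $G \asymp G'$ by \Cref{l:sup}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Commensurability}
\label{s:commensurability}

In this section $\Gamma$ and $\Gamma'$ are arbitrary uniform lattices in $H = \PSL(2,\RR)$.
We identify $S^1$ with $\RR \cup \{\infty\}$.
Let $B$ be the stabiliser of $\infty$, and let $a_t \in B$ be the map $x \mapsto e^{-t}x$.

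\medskip
We consider Radon measures of full support on $\RR$ up to positive scalars.
To topologise the classes, we normalise the integral of a fixed bump function to be one and use vague convergence.
For $h \in H$ we define the class
\[
M(h) = \big[\, h^{-1}\big(\Theta(h\infty, \cdot)\,\nu\big) \big].
\]
The map $M$ is continuous by (G2), and it descends to $\Gamma \backslash H$ by \eqref{e:cocycle}.
In particular its image is compact.
We also have $M(hb) = b^{-1}M(h)$ for $b \in B$.
Taking $b = a_t$ and using compactness, we see that the classes $M(h)$ are uniformly doubling, and hence that $\nu$ is doubling.

\medskip
We need two facts about the diagonal action of $H$ on $X = \Gamma\backslash H \times \Gamma' \backslash H$.
A closed $B$-invariant subset of $X$ is $H$-invariant \cite{Sha-Wei}.
A closed $H$-invariant subset is either $X$ or a finite union of closed orbits \cite{Rat}, \cite{Moz-Sha}.

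\begin{proposition}
\label{p:commensurable}
Suppose that $\nu$ and $\nu'$ are not mutually singular.
Then $\Gamma$ and $\Gamma'$ are commensurable.
\end{proposition}

\begin{proof}
The set $C = \{(x,x') \in X : M(x) = M'(x')\}$ is closed and $B$-invariant.
Suppose that $C = X$.
Then $M$ is constant, so its value is a class fixed by $B$.
Translations are commutators in $B$, so this is the class of the Lebesgue measure, and $\nu$ is absolutely continuous.
This contradicts the singularity theorem of \cite{Ben}, \cite{Kos-Tio}.

\medskip
Hence $C$ is a finite union of closed $H$-orbits.
Set $D = \{g \in H : (\Gamma,\Gamma' g) \in C\}$, so that $(\Gamma h, \Gamma' h') \in C$ exactly when $h'h^{-1} \in D$.
For $g \in D$ the lattices $\Gamma$ and $g^{-1}\Gamma' g$ are commensurable.
So $D$ is a finite union of cosets $\Gamma' g$, and it is closed and discrete.
It remains to show that $e \in D$.

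\medskip
By the differentiation theorem for Radon measures, there is a set of points $\xi$ of positive $\nu$-measure with the following property.
For some $c_\xi > 0$, we have $|\nu' - c_\xi \nu|(I) = o(\nu(I))$ as the arc $I$ centred at $\xi$ shrinks.
Fix such a point and a rotation $h$ with $h0 = \xi$.
The kernels $\Theta(h\infty,\cdot)$ and $\Theta'(h\infty,\cdot)$ are continuous at $\xi$ and $\nu$ is doubling.
So $M(ha_t)$ and $M'(ha_t)$ have the same limit along any sequence $t \to \infty$ for which $(\Gamma h a_t, \Gamma' h a_t)$ converges.
In other words, this orbit approaches $C$.
Thus there are elements $\epsilon_t \to e$ with $(\Gamma h a_t, \Gamma' h a_t \epsilon_t) \in C$.

\medskip
Since $D$ is discrete and $X$ is compact, for large $t$ the element $\epsilon_t$ is the only one with this property in a fixed neighbourhood of $e$.
Therefore $\epsilon_{t+s} = a_s^{-1}\epsilon_t a_s$ for $t$ large and $|s| \leqslant 1$.
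So the element $g = h a_t \epsilon_t a_t^{-1} h^{-1}$ of $D$ is eventually independent of $t$.
As $\epsilon_t(0) = e^t\, (h^{-1}gh)(0)$ tends to $0$, the element $g$ fixes $\xi$.
There are uncountably many choices of $\xi$, the set $D$ is countable, and a non-trivial element of $H$ fixes at most two points.
Hence $e \in D$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fluxes and finite relations}
\label{s:fluxes}

We return to the convex cocompact action of $\Gamma_0$ fixed in \Cref{s:currents}.
We fix a point $\eta \in \Lambda$ that is not fixed by any hyperbolic element of $\Gamma_0$.

\subsection{Contours}

\begin{definition}
A \emph{contour} is an oriented bi-infinite path in $\HH^2$ made of finitely many geodesic pieces, which misses the orbit $\Gamma_0 o$ and does not have $\eta$ as an end.
In the non-uniform case we also require that its ends lie outside $\Lambda$.
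\end{definition}

Let $\sigma \cdot [x,y]$ denote the algebraic intersection number of a path $\sigma$ with the geodesic segment $[x,y]$.
A contour $\sigma$ has a \emph{winding function} $F \from \Gamma_0 \to \ZZ$, determined by requiring that $F(x) - F(y) = \sigma \cdot [x,y]$ and that $F$ vanishes near $\eta$.
It is bounded, and it extends continuously to $\ol\Gamma_0$ minus the ends of $\sigma$.

\medskip
Suppose that we are given
\begin{itemize}
\item a function $\bv \from \Gamma_0 \to \RR^l$ with $|\bv| \lesssim G$ on every closed subset of $\ol\Gamma_0 - \{\eta\}$; and
\item an $l \times m$ matrix $\br$ over $\RR\Gamma_0$ with $\bv * \br = 0$, where $\bv$ is viewed as a row vector.
\end{itemize}
We define the \emph{flux} across $\sigma$ to be the function $k(\sigma) \from \Gamma_0 \to \RR^m$ given by
\[
k(\sigma)(y) = \sum_x \big(\sigma \cdot [x,y]\big)\, \bv(x)\, \br(x^{-1}y).
\]
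The definition also makes sense for rays and compact paths that miss the orbit and have no endpoint on a segment $[x,y]$.
Flux is additive under concatenation.
It is supported within distance $R$ of $\sigma$, where $R$ is the largest value of $d(o,so)$ for $s$ in the support of $\br$.
If $\eta$ is not an end of $\sigma$ then $|k(\sigma)| \lesssim G$.
For a contour, the relation $\bv * \br = 0$ gives
\begin{equation}
\label{e:flux}
k(\sigma) = (F\bv) * \br.
\end{equation}

Let $\lambda$ be either $\nu$ or the counting measure on $\Gamma_0$, and let $\calH = L^2(\lambda)$.
We regard elements of $\calH$ as measures on $\ol\Gamma_0$ with a density with respect to $\lambda$, and we let $\Gamma_0$ act by push-forward.
In both cases $y$ acts with operator norm $\lesssim G(y)^{-1/2}$; for $\lambda = \nu$ this follows from \Cref{l:sup}.
Given $w = (w_1,\dots,w_m) \in \calH^m$, we write
\[
k * w = \sum_{y,j} k_j(y)\, y w_j.
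\]
By (G1), the sum converges absolutely when $k$ is supported near finitely many rays and $|k| \lesssim G$.

\subsection{Two axes}

\begin{lemma}
\label{l:two-axes}
Suppose that $g_1, g_2 \in \Gamma_0$ are hyperbolic elements with no common fixed point.
Suppose that $E_i \subset \calH$ is the closed span of the $\langle g_i \rangle$-orbits of finitely many vectors.
Then $E_1 \cap E_2$ is finite dimensional.
\end{lemma}

\begin{proof}
Fix $i$, write $g = g_i$, and let $g^\pm$ be the fixed points of $g$.
Let $Q \subset \ol\Gamma_0$ be the set of points whose projection to the axis of $g$ lies in a fixed half-open fundamental segment.
The sets $g^n Q$ partition $\ol\Gamma_0 - \{g^\pm\}$, and each compact subset of $\ol\Gamma_0 - \{g^\pm\}$ meets finitely many of them.

\medskip
Consider the $g$-invariant measure $\lambda_g = \sum_n g^n(\lambda|_Q)$.
If $\lambda$ is the counting measure then $\lambda_g = \lambda$.
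If $\lambda = \nu$ then for $\xi \in Q$
\[
\frac{d\lambda}{d\lambda_g}(g^n\xi) = K(g^{-n},\xi) = G(g^n)\,\Theta(g^{-n},\xi).
\]
By (G2) this is bounded above uniformly, and bounded below for each $n$.
So in both cases the identity map on measures is a bounded operator $\calH \to L^2(\lambda_g)$ that commutes with $g$, and the two norms are comparable on compact subsets of $\ol\Gamma_0 - \{g^\pm\}$.

\medskip
The element $g$ is unitary on $L^2(\lambda_g)$.
After complexifying, Fourier series identify this space with $L^2(\RR/\ZZ; L^2(Q))$, with $g$ acting by multiplication by $e^{2\pi i t}$.
The closed span of the orbits of $N$ vectors becomes a direct integral of subspaces of dimension at most $N$.
The orthogonal projection $\Pi$ onto it therefore satisfies $\operatorname{tr}(1_Q \Pi 1_Q) \leqslant N$, and so $1_Q \Pi$ is Hilbert--Schmidt.
The same holds for each $1_{g^nQ}\Pi$.
We conclude that restriction to a compact subset of $\ol\Gamma_0 - \{g_i^\pm\}$ is a compact operator $E_i \to \calH$.

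\medskip
Now cover $\ol\Gamma_0$ by two compact sets, the first avoiding $g_1^\pm$ and the second avoiding $g_2^\pm$.
Restriction to each of them is compact on $E_1 \cap E_2$.
So the unit ball of $E_1 \cap E_2$ is compact.
\end{proof}

\subsection{Truncating a relation}

\begin{proposition}
\label{p:key}
Suppose that $k(\sigma) * w = 0$ for every contour $\sigma$.
Then for every geodesic contour $\sigma$ there are finitely supported functions $k_n \from \Gamma_0 \to \RR^m$ such that
\begin{itemize}
\item $k_n * w = 0$;
\item $k_n \to k(\sigma)$ pointwise; and
\item the $k_n$ are supported in a fixed bounded neighbourhood of $\sigma$, and $|k_n| \lesssim G$ uniformly in $n$.
\end{itemize}
\end{proposition}

\begin{proof}
In the non-uniform case $k(\sigma)$ is already finitely supported.
So we assume that $\Gamma_0$ is uniform.

\medskip
\emph{Step 1: the primitive.}
Fix hyperbolic elements $g_1, g_2$ with no common fixed point.
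Choose a point $p$ that lies on no segment between orbit points, such that the rays $\rho_i$ from $p$ to the attracting fixed points $g_i^+$ miss the orbit.
For $\gamma \in \Gamma_0$, the reverse of $\gamma\rho_1$ followed by $\gamma\rho_2$ is a contour.
So we may define
\[
b(\gamma) = k(\gamma\rho_1) * w = k(\gamma\rho_2) * w.
\]
In the same way, if $\tau$ is a piecewise geodesic path from $\gamma p$ to $\gamma' p$ that misses the orbit, then
\begin{equation}
\label{e:primitive}
b(\gamma) - b(\gamma') = k(\tau) * w.
\end{equation}

Let $N_i$ be the set of orbit points within distance $R$ of $\rho_i$.
It lies in finitely many cosets $\langle g_i \rangle y$.
Let $E_i$ be the closed span of the vectors $yw_j$ with $y \in \langle g_i \rangle N_i$.
The space $Z = E_1 \cap E_2$ is finite dimensional by \Cref{l:two-axes}.
The two expressions for $b(\gamma)$ show that
\begin{equation}
\label{e:Z}
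\gamma^{-1} b(\gamma) \in Z \quad \text{for all } \gamma \in \Gamma_0.
\end{equation}

\medskip
\emph{Step 2: decay.}
We claim that on every closed set $A \subset \ol\Gamma_0 - \{\eta\}$
\begin{equation}
\label{e:decay}
\|\gamma^{-1}b(\gamma)\| \lesssim G(\gamma).
\end{equation}
Cover $\ol\Gamma_0$ by closed sets $A_1, A_2$ with $g_i^+ \notin A_i$.
Given $\gamma \in A$, choose $i$ with $\gamma^{-1} \in A_i$.
By (G2) the kernel $\Theta$ is bounded on $A_i \times N_i$, so for $y \in N_i$
\[
G(\gamma y) = \Theta(\gamma^{-1},y)\, G(\gamma)\, G(y) \lesssim G(\gamma)\,G(y).
\]
The Gromov product of $\gamma^{-1}$ and $y$ is also bounded, so the Gromov product of $\gamma$ and $\gamma y$ is at least $|\gamma|$ minus a constant.
Hence $\gamma N_i$ is close to $\gamma$ in $\ol\Gamma_0$ when $|\gamma|$ is large.
As no $\gamma g_i^+$ equals $\eta$, all the sets $\gamma N_i$ under consideration lie in one closed set that avoids $\eta$.
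Therefore $|k(\gamma\rho_i)(\gamma y)| \lesssim G(\gamma)G(y)$, and
\[
\|\gamma^{-1}b(\gamma)\| \lesssim G(\gamma) \sum_{y \in N_i} G(y)^{1/2} \lesssim G(\gamma).
\]

\medskip
\emph{Step 3: the primitive is a finite sum.}
Let $L \subset \calH$ be the algebraic span of all the vectors $yw_j$.
It is $\Gamma_0$-invariant, so $\Gamma_0$ acts on the vector space $\calH/L$.
By \eqref{e:primitive}, all the vectors $b(\gamma)$ have the same class $z \in \calH/L$.
By \eqref{e:Z}, the whole orbit of $z$ lies in the image of $Z$.
So this orbit spans a finite dimensional representation $Y$ of $\Gamma_0$.

\medskip
Apply \eqref{e:decay} to the closure of $\langle g_1 \rangle$.
The quotient map is continuous on the finite dimensional space $Z$, so $g_1^n z \to 0$ in $Y$ both as $n \to +\infty$ and as $n \to -\infty$.
The first limit puts $z$ in the sum of the generalised eigenspaces of $g_1$ with eigenvalues of modulus less than one.
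The second puts it in the sum of those with modulus greater than one.
Hence $z = 0$, and $\gamma^{-1}b(\gamma) \in Z \cap L$ for all $\gamma$.

\medskip
\emph{Step 4: truncation.}
Choose a linear map $S \from Z \cap L \to (\RR\Gamma_0)^m$ with $S(x) * w = x$ for all $x$, and set
\[
\tilde b(\gamma) = \delta_\gamma * S(\gamma^{-1}b(\gamma)).
\]
Then $\tilde b(\gamma) * w = b(\gamma)$, and $\tilde b(\gamma)$ is supported within a bounded distance of $\gamma$.
By \eqref{e:decay} and the Harnack inequality, $|\tilde b(\gamma)| \lesssim G$ uniformly for $\gamma$ in a bounded neighbourhood of $\sigma$.

\medskip
Choose orbit points $\gamma_n^-$ and $\gamma_n^+$ within a bounded distance of $\sigma$ that converge to its initial and terminal ends.
Let $\tau_n$ go from $\gamma_n^- p$ to $\sigma$ by a segment of bounded length, follow $\sigma$, and then go to $\gamma_n^+ p$ by a segment of bounded length, always missing the orbit.
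Set
\[
k_n = k(\tau_n) - \tilde b(\gamma_n^-) + \tilde b(\gamma_n^+).
\]
Then $k_n * w = 0$ by \eqref{e:primitive}, and the other two properties hold by construction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Positivity}
\label{s:positivity}

\Cref{p:key} produces relations with coefficients of both signs.
In this section we prepare to replace them by positive ones.

\medskip
Write $\Gamma$ as a finite disjoint union of cosets $\Gamma_0 t$, with $e$ among the representatives.
A function on $\Gamma$ is then a row vector of functions on $\Gamma_0$, and right convolution by an element of $\RR\Gamma$ is given by a matrix over $\RR\Gamma_0$.
We place $yt$ at the point $yo$ of $\HH^2$, and we extend winding functions by $F(yt) = F(y)$.
We do the same for $\Gamma'$.

\medskip
For a function $a$ on $\Gamma$ we write $K_a(\xi) = \sum_y a(y)K(y,\xi)$, so that $a * \nu = K_a\, \nu$.
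For a contour $\sigma$ with winding function $F$ we set
\[
a_\sigma = (Fv_\eta) * (1-\mu).
\]
By \eqref{e:flux}, this is the flux for $\bv = v_\eta$ and $\br = 1-\mu$.
In particular it is summable.

\begin{lemma}
\label{l:slice}
We have $a_\sigma * G = Fv_\eta$.
Moreover $K_{a_\sigma}(\xi) = F(\xi)\,\Theta(\eta,\xi)$ for every $\xi \in \Lambda$ that is not an end of $\sigma$, where the right side is zero near $\eta$.
\end{lemma}

\begin{proof}
Since $F$ vanishes near $\eta$, we have $|Fv_\eta| \lesssim G$.
So $Fv_\eta \in \ell^2(\Gamma)$ and the first identity follows from (G1).
Evaluating it at $z$ and dividing by $G(z)$ gives
\[
\sum_y a_\sigma(y)\, G(y,e)\, \Theta(y,z) = F(z)\,\Theta(\eta,z).
\]
The support of $a_\sigma$ accumulates only at the ends of $\sigma$.
So $\Theta(y,z)$ is bounded for $y$ in this support and $z$ near $\xi$, and we may let $z \to \xi$ by dominated convergence.
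\end{proof}

\begin{lemma}
\label{l:separation}
Suppose that $V \subseteq \RR\Gamma$ is a linear subspace.
Suppose that for every choice of $\eta$ as in \Cref{s:fluxes} and every geodesic contour $\sigma$, the function $a_\sigma$ is a pointwise limit of elements $a_n \in V$ that are supported in a fixed bounded neighbourhood of $\sigma$ and satisfy $|a_n| \lesssim G$ uniformly.
Then there is $a \in V$ with $K_a > 0$ everywhere on $\Lambda$.
\end{lemma}

\begin{proof}
Suppose not.
By the Hahn--Banach theorem, there is a non-zero positive measure $f$ on $\Lambda$ with $\int K_a \, df = 0$ for all $a \in V$.
So the positive harmonic function $u = \int K(\cdot,\xi)\,df(\xi)$ satisfies $\sum_y a(y)u(y) = 0$ for all $a \in V$.

\medskip
We claim that for Lebesgue-almost every $\zeta \in S^1$ the function $Gu$ is summable over every bounded neighbourhood of the ray $[o,\zeta)$.
Let $B_n \subset \Gamma$ consist of the elements within distance $n$ of $o$.
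The sum of $\mu^{*j}(y)u(y)$ over $B_n$ is at most $u(e)$ by harmonicity.
By (G1) it is also at most $Ce^{Cn}\theta^j$ for some constant $C$.
Summing over $j$, we find that the sum of $Gu$ over $B_n$ is $O(n)$.
The directions whose rays pass within a given distance of $y$ have Lebesgue measure $O(e^{-d(o,y)})$.
As $\sum_n n e^{-n}$ converges, the claim follows by integrating over $\zeta$.

\medskip
Let $\sigma$ be a geodesic contour whose ends satisfy the claim and are not atoms of $f$.
Dominated convergence, Fubini's theorem and \Cref{l:slice} give
\[
0 = \lim_n \sum_y a_n(y)u(y) = \sum_y a_\sigma(y)u(y) = \int F(\xi)\,\Theta(\eta,\xi)\,df(\xi).
\]
Of the two arcs cut off by $\sigma$, the function $F$ is zero on the one containing $\eta$ and is a non-zero constant on the other.
So the second arc has $f$-measure zero.
Such arcs cover $\Lambda - \{\eta\}$.
Using two different points $\eta$ we get $f = 0$, a contradiction.
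\end{proof}

\begin{lemma}
\label{l:sweeping}
Suppose that $a \in \RR\Gamma$ satisfies $K_a > 0$ on $\Lambda$.
Then there is a non-zero $\alpha \in \RR\Gamma$ with $\alpha \geqslant 0$ such that $\alpha * \nu = a * \nu$ and $\alpha * G - a * G$ is finitely supported.
\end{lemma}

\begin{proof}
Let $\Phi = a * G$.
Since $\Phi(y)/G(y) \to K_a(\xi)$ as $y \to \xi$, the function $\Phi$ is positive outside a finite set $T$.
We enlarge $T$ to contain the support of $a$.
Let $T'$ be the finite set of points outside $T$ that the walk can reach from $T$ in one step, and let $t = \min_{T'} \Phi > 0$.
Define $\Psi = t$ on $T$ and $\Psi = \min(\Phi,t)$ elsewhere.

\medskip
We check that $\Psi * \mu \leqslant \Psi$.
This is clear at points where $\Psi = t$.
If $\Psi(y) < t$ then $y \notin T \cup T'$, and so $(\Psi * \mu)(y) \leqslant (\Phi * \mu)(y) = \Phi(y) = \Psi(y)$.
Since $\Phi$ tends to zero at infinity, $\Psi - \Phi$ is finitely supported.
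So
\[
\alpha = \Psi * (1-\mu) = a + (\Psi - \Phi) * (1-\mu)
\]
is non-negative and finitely supported, and $\alpha * G - a * G = \Psi - \Phi$.
As $(1-\mu) * \nu = 0$, we have $\alpha * \nu = a * \nu \neq 0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stationary measures and Green functions}
\label{s:proofs}

In the next two propositions we assume that $\Gamma$ and $\Gamma'$ are commensurable and that $\nu$ and $\nu'$ are not mutually singular.
Given $\eta$, we set
\[
v(y) = v_\eta(y) = \frac{d(y\check\nu)}{d\check\nu}(\eta), \qquad v'(y) = \phi(\eta)\, v'_\eta(y) = \frac{d(y\check\nu')}{d\check\nu}(\eta),
\]
for $y$ in $\Gamma$ and $\Gamma'$ respectively.
We view $\bv = (v,v')$ as a row vector of functions on $\Gamma_0$.
Since $G' \asymp G$ on $\Gamma_0$ by \Cref{l:currents}, it satisfies the bound required in \Cref{s:fluxes}.
For a contour $\sigma$ we write $a'_\sigma = (Fv') * (1-\mu')$.

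\begin{proposition}
\label{p:measures}
There are finitely supported probability distributions $\alpha$ on $\Gamma$ and $\alpha'$ on $\Gamma'$ with $\alpha * \nu = \alpha' * \nu'$.
\end{proposition}

\begin{proof}
Let $\br$ be the matrix of the map $(u,u') \mapsto (u * (1-\mu),\, u' * (1-\mu'))$.
Then $\bv * \br = 0$, and $k(\sigma) = (a_\sigma, a'_\sigma)$ by \eqref{e:flux}.
Take $\calH = L^2(\nu)$.
Let $w$ consist of the measures $t\nu$ and $-\kappa\, t'\nu'$, where $t$ and $t'$ run over the coset representatives.
These lie in $\calH$ by \Cref{l:currents}, and
\[
(a,a') * w = a * \nu - \kappa\, a' * \nu'.
\]
By \Cref{l:slice} for both walks and \eqref{e:slices}, we have $k(\sigma) * w = 0$ for every contour.

\medskip
Let $V$ be the space of $a \in \RR\Gamma$ such that $a * \nu = a' * \nu'$ for some $a' \in \RR\Gamma'$.
By \Cref{p:key}, it satisfies the hypothesis of \Cref{l:separation}.
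So there is such a pair $(a,a')$ with $K_a > 0$.
Then $K'_{a'} > 0$ as well, since $d\nu'/d\nu$ is positive and continuous.
By \Cref{l:sweeping}, we may replace $a$ and $a'$ by non-negative elements.
They have the same total mass, and we divide by it.
\end{proof}

\begin{proposition}
\label{p:green}
Condition (3) of \Cref{t:main} holds.
\end{proposition}

\begin{proof}
By \Cref{l:currents}, the measures $\check\nu$ and $\check\nu'$ are equivalent.
So \Cref{p:measures} applied to the reflected walks gives finitely supported probability distributions $\beta, \beta'$ whose reflections satisfy $\check\beta * \check\nu = \check\beta' * \check\nu'$.
Translate this identity by $y \in \Gamma_0$ and evaluate the continuous densities with respect to $\check\nu$ at $\eta$.
We get
\[
v * \beta = v' * \beta' \quad \text{on } \Gamma_0.
\]
Hence $\bv * \br = 0$, where $\br$ is now the matrix of the map
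\[
(u,u') \mapsto \big(u * (1-\mu),\ u' * (1-\mu'),\ (u * \beta)|_{\Gamma_0} - (u' * \beta')|_{\Gamma_0}\big).
\]
By \eqref{e:flux}, the flux is $k(\sigma) = (a_\sigma, a'_\sigma, d_\sigma)$ with $d_\sigma = ((Fv) * \beta)|_{\Gamma_0} - ((Fv') * \beta')|_{\Gamma_0}$.

\medskip
Take $\calH = \ell^2(\Gamma_0)$.
Let $w$ consist of the restrictions to $\Gamma_0$ of the functions $\delta_t * G * \beta$, $-\delta_{t'} * G' * \beta'$ and $-\delta_e$.
Then
\[
(a,a',d) * w = (a * G * \beta)|_{\Gamma_0} - (a' * G' * \beta')|_{\Gamma_0} - d.
\]
Since $a_\sigma * G = Fv$ and $a'_\sigma * G' = Fv'$ by \Cref{l:slice}, we have $k(\sigma) * w = 0$ for every contour.

\medskip
Let $V$ be the space of $a \in \RR\Gamma$ such that, for some $a' \in \RR\Gamma'$, the functions $a * G * \beta$ and $a' * G' * \beta'$ agree at all but finitely many elements of $\Gamma_0$.
By \Cref{p:key} and \Cref{l:separation}, there is such a pair $(a,a')$ with $K_a > 0$.
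As $z \to \xi$ in $\Gamma_0$, we have
\[
\frac{(a * G * \beta)(z)}{(G * \beta)(z)} \to K_a(\xi), \qquad \frac{(a' * G' * \beta')(z)}{(G' * \beta')(z)} \to K'_{a'}(\xi).
\]
The numerators are eventually equal and the denominators are comparable, so $K'_{a'} > 0$.
By \Cref{l:sweeping}, we may replace $a$ and $a'$ by non-zero non-negative elements, changing the two functions at only finitely many points.
Normalising these elements gives $\alpha$, $\alpha'$ and $c$.
\end{proof}

\begin{proof}[Proof of \Cref{t:main}]
Suppose that (1) holds.
The lattices are commensurable, by hypothesis or by \Cref{p:commensurable}.
So (2) and (3) follow from \Cref{p:measures} and \Cref{p:green}.
Condition (2) implies (1) because $\alpha * \nu$ is equivalent to $\nu$ and $\alpha' * \nu'$ is equivalent to $\nu'$.

\medskip
Suppose that (3) holds.
By the Harnack inequality $G \asymp G'$ on $\Gamma_0$, so $K(x,\xi) \asymp K'(x,\xi)$ uniformly in $x \in \Gamma_0$ and $\xi$.
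Hence the $\mu'$-harmonic function $u = \int K'(\cdot,\xi)\,d\nu(\xi)$ is bounded on $\Gamma_0$.
By the Harnack inequality it is bounded on $\Gamma'$, say by $C$.
Applying (G3) to $u$ and $C - u$, we get $\nu \leqslant C\nu'$.
So (1) holds.
\end{proof}

\begin{proof}[Proof of \Cref{c:matrix}]
A torsion-free lattice is a free group or a closed surface group, so it is an extension of $\ZZ$ by a free group.
For such a group, the division closure $\mathcal{D}$ of $\RR\Gamma$ in the algebra of operators affiliated to the group von Neumann algebra is a division ring, by a theorem of Linnell.
Moreover, an $n \times n$ matrix $A$ over $\RR\Gamma$ fails to be invertible over $\mathcal{D}$ exactly when some $A \oplus I_s$ is the product of an $(n+s) \times (n+s-1)$ matrix and an $(n+s-1) \times (n+s)$ matrix over $\RR\Gamma$.
See \cite[Theorem B and the discussion following it]{Hen-Lop}.

\medskip
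By (G1), the inverses of $1-\mu$ and $1-\mu'$ in $\mathcal{D}$ are $G$ and $G'$.
So the $3 \times 3$ matrix in the statement fails to be invertible exactly when its Schur complement
\[
d - \alpha * G * \beta + c\,\alpha' * G' * \beta'
\]
is zero.
The existence of such data is condition (3).
Once $s$ and all the supports are fixed, the factorisation is a finite system of polynomial equations and inequalities with integer coefficients.
The last claim follows from the Tarski--Seidenberg theorem.
\end{proof}

\begin{proof}[Proof of \Cref{c:abelian}]
Irreducible random walks on $\ZZ^n$ are transient for $n \geqslant 3$, so $G$ and $G'$ have finite sums over the fibres of $\psi$.
We may therefore push the identity $\alpha * G * \beta - c\,\alpha' * G' * \beta' = d$, where $d \in \RR\Gamma$, forward to $\ZZ^n$.
Convolving with the images of $1-\mu$ and $1-\mu'$ gives the identity of Laurent polynomials
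\[
\hat\alpha\hat\beta\, P' = (c\,\hat\alpha'\hat\beta' + \hat d\, P')\, P,
\]
where a hat denotes the image in the group algebra of $\ZZ^n$.
At $(1,\dots,1)$ the factors multiplying $P'$ and $P$ take the values $1$ and $c$.
This proves the first claim.

\medskip
For the second, let $\psi$ be the abelianisation.
Then $P = 1 - \sum_j (p_j z_j + q_j z_j^{-1})$ with all $p_j, q_j > 0$.
We have $-z_1P = p_1z_1^2 - Wz_1 + q_1$, where $W$ is a Laurent polynomial in the other variables with at least three terms.
A non-trivial factorisation would have two factors linear in $z_1$ with monomial coefficients, and then $W$ would have at most two terms.
So $P$ is irreducible, and likewise $P'$.
If the measures are not mutually singular then $P'$ is a scalar times a monomial times $P$.
Comparing supports and constant terms gives $P = P'$, that is, $\mu = \mu'$.
\end{proof}

\end{document}
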